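\documentclass[a4paper,11pt]{amsart}

\usepackage{amsmath,amsthm,amsfonts,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\renewcommand{\P}{\mathbb{P}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\Mb}{\overline{\mathcal{M}}}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sp}{Sp}

\begin{document}

\title[Tautological families and denominators]{Degrees of tautological families and denominators of Gromov--Witten invariants}
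\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine, up to finitely many values, the degrees of the finite covers of the stack of stable curves of genus $g$ by varieties: they are the multiples of the Minkowski number $T_{2g}$. Passing to stable maps, we show that every Gromov--Witten invariant of genus $g$ and degree $d$ of a smooth projective $r$-fold has denominator dividing $T_{2g}(d!)^{2r+1}$. The factor $T_{2g}$ and the exponent $2r+1$ are optimal. We also compute the least common multiple of the orders of the automorphism groups of stable curves, solving a problem of Liu and Xu.
\end{abstract}

\maketitle

\section{Introduction}

All stacks below are separated Deligne--Mumford stacks of finite type over $\C$, and $v_p$ denotes the $p$-adic valuation. A \emph{cover} of an integral stack is a finite surjective morphism to it from an integral scheme. Thus a cover of the stack $\Mb_{g,n}$ of stable curves is a finite cover of the coarse moduli space together with a tautological family of curves on it. Degrees are measured over the stack. They agree with degrees over the coarse space, except for a factor $2$ when $(g,n)=(1,1)$ or $(2,0)$. The \emph{Minkowski number} $T_{2g}$ is defined by
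\begin{equation}\label{mink}
v_p(T_{2g})=k+v_p(k!),\qquad k=\left\lfloor \frac{2g}{p-1}\right\rfloor ,
\end{equation}
so that $T_0=1$, $T_2=24$, $T_4=5760$ and $T_6=2903040$.

Intersection numbers on a moduli stack become integers on a cover. We study two related problems: which degrees such covers can have, and which denominators can occur, for stable curves and more generally for stable maps.

The study of these denominators goes back to Itzykson and Zuber \cite{IZ}, who considered integrals of $\psi$-classes and compared them with automorphism groups of curves. It was continued by Liu and Xu \cite{LX1}, \cite{LX2}. In \cite[section 4]{LX1} they also bounded from below the least common multiple $S_g$ of the orders of the automorphism groups of stable curves of genus $g$, and conjectured that their bounds are exact. The strongest result so far is due to Holmes \cite{Hol}, who proved that the least common denominator of the Hodge integrals of genus $g$ is $T_{2g}$. He deduced that $S_g$ divides $T_{2g}$, which gives the sharp upper bound for the odd part of $S_g$. Hodge integrals belong to the Gromov--Witten theory of a point. Here we treat arbitrary targets and arbitrary integral classes.

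Section \ref{section1} collects some general facts on covers of stacks. In section \ref{section2} we prove that the degree of every cover of $\Mb_{g,n}$ is divisible by $T_{2g}$ and that every sufficiently large multiple occurs (Theorem \ref{curves}). The same number clears the denominator of every integral cohomology class, tautological or not, on every closed substack. In Theorem \ref{aut} we show that $S_g=T_{2g}/2^g$.

The main result is Theorem \ref{maps} in section \ref{section3}, which concerns stable maps. It has the following consequence (Corollary \ref{GW}). Let $X$ be a smooth projective variety of dimension $r$, and let $d$ be the degree of a curve class $\beta$ with respect to an ample and globally generated line bundle. Then
$$
T_{2g}\,(d!)^{2r+1}\int_{[\Mb_{g,n}(X,\beta)]^{\rm vir}}\alpha\ \in\ \Z
\qquad\text{for all }\alpha\in H^*(\Mb_{g,n}(X,\beta),\Z).
$$
The exponent drops to $3$ if $X$ has only finitely many rational curves of degree at most $d$. As an application, the descendant potential of $X$, summed over all genera, converges $p$-adically on an explicit domain (Corollary \ref{padic}). Theorem \ref{sharp} shows that the bound of Theorem \ref{maps} is exact for $\P^r$ at all primes $p>\max(d/2,2r)$, and is optimal up to a factor exponential in $d$ and independent of $g$ and $n$. We do not find the exact bound at the smaller primes, nor do we decide whether $\Mb_{g,n}$ has a cover of degree exactly $T_{2g}$.

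Several of our tools are classical. Level structures on stable curves were treated by Deligne \cite{Del}, and taking a greatest common divisor over all levels is Minkowski's argument (see \cite{Ser}). The construction of covers by slicing a projective bundle is due to Kresch and Vistoli \cite{KV}. Marking the intersections of a stable map with auxiliary divisors is the device used by Fulton and Pandharipande \cite{FP} to build local charts, and by Cieliebak and Mohnke \cite{CM} to define symplectic invariants in genus zero, where a factorial denominator also appears. The point of section \ref{section3} is that an explicit number of divisors stabilizes all the fibers of a complete family at once.

\section{Auxiliary results on covers of stacks}\label{section1}

Recall that a morphism of stacks is representable if and only if it is injective on the automorphism groups of geometric points. By an \emph{alteration} of an integral proper stack $\cZ$ we mean a representable, surjective, generically finite morphism to $\cZ$ from an integral proper stack. Its degree is a positive integer.

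\begin{definition}
For an integral proper stack $\cZ$, let $\ind(\cZ)$ be the greatest common divisor of the degrees of the alterations of $\cZ$ by algebraic spaces. For any proper stack $\cX$, let $\Ind(\cX)$ be the least common multiple of the numbers $\ind(\cZ)$, where $\cZ$ runs over the integral proper stacks with a representable morphism to $\cX$.
\end{definition}

The number $\Ind(\cX)$ will be finite in all the cases we consider.

\begin{lemma}\label{basic}
Let $\cZ$ be an integral proper stack.
\begin{itemize}
\item[(i)] For every $\alpha\in H^*(\cZ,\Z)$ we have $\ind(\cZ)\int_{\cZ}\alpha\in\Z$.
\item[(ii)] If $\cZ'\to\cZ$ is an alteration of degree $e$, then $\ind(\cZ)$ divides $e\cdot\ind(\cZ')$.
\item[(iii)] If $\cX'\to\cX$ is a representable morphism of proper stacks, then $\Ind(\cX')$ divides $\Ind(\cX)$.
\end{itemize}
\end{lemma}

\begin{proof}
If $\pi:Y\to\cZ$ is an alteration of degree $e$ by an algebraic space, then $e\int_\cZ\alpha=\int_Y\pi^*\alpha$ is an integer. This gives (i). The other assertions follow by composing morphisms.
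\end{proof}

\begin{proposition}\label{galois}
Let $\cX$ be a normal integral proper stack and let $G$ be a finite group. Suppose that the normalization $Y$ of $\cX$ in some $G$-torsor over a dense open substack is a scheme. Then $\Ind(\cX)$ divides $|G|$.
\end{proposition}

\begin{proof}
If $U$ is a scheme \'etale over $\cX$, then $(Y\times_\cX U)/G=U$ because $U$ is normal. So $G$ is transitive on the points of each geometric fiber of $Y\to\cX$.

Let $\cZ\to\cX$ be representable, with $\cZ$ integral and proper. Then $Y\times_\cX\cZ$ is an algebraic space, finite and surjective over $\cZ$. Its reduced irreducible components that dominate $\cZ$ are alterations. The sum of their degrees is the number of points in the geometric generic fiber. This number is divisible by $\ind(\cZ)$, and it divides $|G|$ by transitivity.
\end{proof}

The reason for allowing all representable morphisms in the definition of $\Ind$ is that we then control virtual classes as well.

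\begin{proposition}\label{virtual}
Let $\cX$ be a proper stack with a perfect obstruction theory admitting a global resolution. Then $\Ind(\cX)\int_{[\cX]^{\rm vir}}\alpha\in\Z$ for every $\alpha\in H^*(\cX,\Z)$.
\end{proposition}

\begin{proof}
By definition \cite[section 5]{BF}, the virtual class is the intersection of a closed cone $\mathfrak C$ in a vector bundle $E$ on $\cX$ with the zero section. Let $q:\P(E\oplus\O)\to\cX$ be the projective completion, let $Q$ be its universal quotient bundle, and let $\overline{\mathfrak C}$ be the closure of the cone. Then
$$
[\cX]^{\rm vir}=q_*\bigl(c_{\rm top}(Q)\cap[\overline{\mathfrak C}]\bigr)
$$
(see \cite[Proposition 3.3]{Ful}). Write $[\overline{\mathfrak C}]=\sum a_i[\cZ_i]$, where the $a_i$ are integers and the $\cZ_i$ are integral closed substacks. Each $\cZ_i$ is proper and representable over $\cX$. Now apply Lemma \ref{basic}(i) to the restriction of $c_{\rm top}(Q)\,q^*\alpha$ to $\cZ_i$.
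\end{proof}

The rest of this section serves to pass from a greatest common divisor to actual irreducible covers. We use a variant of the slicing argument of \cite{KV}.

\begin{lemma}\label{slice}
Let $W\to M$ be a morphism of projective varieties and let $H$ be a very ample divisor on $W$. Let $Y\subset W$ be a closed subset, finite over $M$, and let $\mathcal F$ be a coherent sheaf on $W$ which is invertible outside $Y$. Then, for $k\gg0$, a general section of $\mathcal F(kH)$ is non-zero at the generic point of every positive-dimensional component of every fiber.
\end{lemma}

\begin{proof}
Choose $k_0$ such that $\mathcal F(k_0H)$ is globally generated. Let $F$ be a positive-dimensional component of a fiber. It is not contained in $Y$, so some section $s$ of $\mathcal F(k_0H)$ is non-zero at its generic point. The products of $s$ with the sections of $\O((k-k_0)H)$ span a space of dimension at least $k-k_0+1$ on $F$. Hence, for $k\ge k_0+\dim M$, the sections that fail over a given point of $M$ form a finite union of subspaces of codimension greater than $\dim M$. The union of these sets over all points of $M$ is not dense.
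\end{proof}

\begin{proposition}\label{multiples}
Let $\cX$ be a smooth integral stack of positive dimension with projective coarse space $M$. Suppose that $\cX$ has a cover, and a vector bundle $E$ on whose fibers the automorphism groups act faithfully. Let $\delta$ be the greatest common divisor of the degrees of the covers of $\cX$. Then every sufficiently large multiple of $\delta$ is the degree of a cover.
\end{proposition}

\begin{proof}
Put $V=(E\oplus\O)^{\oplus N}$ with $N>\dim M+1$. Let $P$ be the coarse space of $\P(V)$. It is a projective variety whose fibers over $M$ have dimension $e={\rm rk}\,V-1$. Let $S\subset P$ be the closed set of points with non-trivial automorphisms. Every eigenspace of a non-trivial automorphism on a fiber of $V$ has codimension at least $N$, so
$$
\dim S\le\dim M+e-N.
$$
The complement $P-S$ is a smooth scheme, open in $\P(V)$, and in particular it maps to $\cX$.

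Choose finitely many covers $Y_i\to\cX$ whose degrees have greatest common divisor $\delta$. Each $Y_i$ is projective. Take a general section of a globally generated twist of the pull-back of $V$ to $Y_i$. Since $N>\dim Y_i$, it vanishes nowhere and defines a morphism $Y_i\to P-S$ over $\cX$. The image is a cover of $\cX$ whose degree divides that of $Y_i$. We may therefore assume that $Y=\bigcup Y_i$ is a closed subset of $P$ disjoint from $S$.

Now cut $P$ successively by $e-1$ general hypersurfaces of large degree containing $Y$. Before each cut, $Y$ has codimension at least two. By Bertini's theorem, each section is irreducible and is smooth at the generic points of $Y$. Each cut lowers the maximal dimension of the fibers by one, by Lemma \ref{slice} applied to the ideal of $Y$. It also lowers the dimension of the intersection with $S$. The last section misses $S$, since $\dim M+1-N<0$. Its normalization $W$ is thus a projective variety of dimension $\dim M+1\geq 2$ which maps to $\cX$ with fibers of dimension at most one. The $Y_i$ lift birationally to prime divisors on $W$.

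A Weil divisor on $W$ has a degree over $\cX$, computed on the generic fiber, and this degree depends only on its linear equivalence class. Let $H$ be very ample on $W$, of degree $h>0$, and let $D$ be an integral combination of the lifted $Y_i$. For $k\gg0$ the system $|D+kH|$ has no fixed components and defines a birational map, so its general member is a prime divisor. By Lemma \ref{slice} applied to $\O(D)$, this member contains no curve lying in a fiber. Hence it is a cover of $\cX$ of degree $\deg D+kh$.

Taking $D=0$ shows that $\delta$ divides $h$. To conclude, choose finitely many $D$, of degrees $0,\delta,\ldots,h-\delta$.
\end{proof}

\section{Degrees of tautological families of stable curves}\label{section2}

In this section $2g-2+n>0$. We shall use that the morphisms forgetting marked points are representable, together with the following known results.

\begin{theorem}[Deligne--Mumford, Deligne, Witten--Kontsevich]\label{known}
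\hspace{0cm}
\begin{itemize}
\item[(i)] The automorphism group of a stable curve $C$ of genus $g\ge2$ acts faithfully on $\Pic^0(C)$ \cite[Theorem 1.13]{DM}.
\item[(ii)] Let $\ell\ge3$ be a prime, and let $\cX$ be $\Mb_g$ with $g\ge2$, or $\Mb_{1,1}$. The normalization of $\cX$ in the $\Sp_{2g}(\F_\ell)$-torsor of symplectic level $\ell$ structures on smooth curves is a projective scheme \cite{Del}, \cite[2.24]{dJ}. For $\Mb_{1,1}$ it is the modular curve $X(\ell)$.
\item[(iii)] For $g,n\ge1$ we have $\int_{\Mb_{g,n}}\psi_1^{3g-3+n}=1/(24^g\,g!)$ \cite{Kon}, \cite{IZ}.
\end{itemize}
\end{theorem}

In (iii) the case of general $n$ follows from $n=1$ by the string equation. We also need Minkowski's computation and a supply of very symmetric curves. Curves of the kind used below appear in \cite{LX1} and \cite{LX2}.

\begin{lemma}\label{gcd}
For every prime $p$ there is a prime $\ell\ge3$ such that
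$$
v_p(|\Sp_{2g}(\F_\ell)|)=v_p(T_{2g}).
$$
Moreover, $v_2(T_{2g})=3g+v_2(g!)$.
\end{lemma}

\begin{proof}
The second assertion follows from $v_2((2g)!)=g+v_2(g!)$. The order of the group is $\ell^{g^2}\prod_{i=1}^g(\ell^{2i}-1)$. For $p=2$ take $\ell=3$ and use $v_2(3^{2i}-1)=3+v_2(i)$. For odd $p$ take $\ell$ to be a primitive root modulo $p^2$. Then $v_p(\ell^{2i}-1)$ equals $1+v_p(j)$ if $2i=(p-1)j$, and equals zero if $p-1$ does not divide $2i$. Summing over $j$ gives (\ref{mink}).
\end{proof}

\begin{lemma}\label{trees}
Let $g\ge1$ and let $p$ be a prime. There is a stable $n$-pointed curve $C$ of genus $g$ such that
$$
v_p(|\Aut(C)|)\ge
\begin{cases}
v_p(T_{2g})&\text{if $p$ is odd,}\\
2g+v_2(g!)&\text{if $p=2$.}
\end{cases}
$$
\end{lemma}

\begin{proof}
For odd $p$ let $B_0$ be the curve $y^2=x^p-1$ of genus $(p-1)/2$, marked at infinity, and put $a=1$ and $k=\lfloor 2g/(p-1)\rfloor$. For $p=2$ let $B_0$ be the elliptic curve $y^2=x^3-x$, and put $a=2$ and $k=g$. In both cases the pointed curve $B_0$ has an automorphism of order $p^a$.

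Define $B_{j+1}$ by attaching $p$ copies of $B_j$, along their marked points, to $\P^1$ at the $p$-th roots of unity, and marking $0\in\P^1$. An iterated wreath product of order $p^{\,ap^j+v_p(p^j!)}$ acts on the pointed curve $B_j$. It acts faithfully on the union of the components of positive genus.

Let $k=\sum k_jp^j$ be the expansion in base $p$. To one more copy of $\P^1$ attach $k_j$ copies of $B_j$ for each $j$. If the total genus is less than $g$, attach also a smooth curve of the missing genus. Put the $n$ marked points on this $\P^1$ and stabilize. The product of the groups above acts faithfully on the resulting curve, and its order is $p^{\,ak+v_p(k!)}$.
\end{proof}

\begin{theorem}\label{curves}
\hspace{0cm}
\begin{itemize}
\item[(i)] We have $\Ind(\Mb_{g,n})=\ind(\Mb_{g,n})=T_{2g}$.
\item[(ii)] The image of $\int:H^{*}(\Mb_{g,n},\Z)\to\Q$ is $T_{2g}^{-1}\Z$.
\item[(iii)] Let $g\ge1$. The degree of every cover of $\Mb_{g,n}$ is a multiple of $T_{2g}$, and every sufficiently large multiple of $T_{2g}$ is the degree of a cover.
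\end{itemize}
\end{theorem}

\begin{proof}
For $g=0$ the stack is a smooth projective variety and there is nothing to prove. Let $g\ge1$. By Theorem \ref{known}(ii), Proposition \ref{galois} and Lemma \ref{basic}(iii), the number $\Ind(\Mb_{g,n})$ divides $|\Sp_{2g}(\F_\ell)|$ for all primes $\ell\ge3$. By Lemma \ref{gcd} it divides $T_{2g}$. In particular, the image in (ii) is a subgroup of $T_{2g}^{-1}\Z$.

To see that it is the whole group, we find for every $p$ an element of valuation $-v_p(T_{2g})$. Since $\Mb_{g,n}$ is smooth, the reduced closed substack supported at a point $[C]$ has an integral cohomology class. Its integral is $1/|\Aut(C)|$, so Lemma \ref{trees} takes care of odd $p$. For $p=2$ we use the number $1/(24^gg!)$. It lies in the image by Theorem \ref{known}(iii); when $n=0$, we push the class forward along the representable morphism $\Mb_{g,1}\to\Mb_g$. This proves (ii). By Lemma \ref{basic}(i), $T_{2g}$ divides $\ind(\Mb_{g,n})$, which in turn divides $\Ind(\Mb_{g,n})$. This proves (i) and the first half of (iii).

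Finally, pull the level covers back to $\Mb_{g,n}$. As in the proof of Proposition \ref{galois}, their dominating components are covers, and the sum of their degrees divides $|\Sp_{2g}(\F_\ell)|$. So the greatest common divisor of the degrees of all covers is $T_{2g}$. The automorphism group of a stable pointed curve acts faithfully on the sections of the cube of the log canonical bundle, which is very ample. Hence Proposition \ref{multiples} applies and gives the second half of (iii).
\end{proof}

\begin{remark}
Part (ii) contains the upper bound in the theorem of Holmes \cite{Hol}. His lower bound says more than ours in one respect: the full denominator is already attained by Hodge integrals when $n$ is allowed to vary.
\end{remark}

We can now compare the degrees of covers with the obstruction coming from individual curves. The two differ exactly by a factor $2^g$.

\begin{theorem}\label{aut}
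For $g\ge2$ the least common multiple of the orders of the automorphism groups of stable curves of genus $g$ is $S_g=T_{2g}/2^g$. That is, $v_2(S_g)=2g+v_2(g!)$, and $v_p(S_g)$ is given by (\ref{mink}) for odd $p$.
\end{theorem}

\begin{proof}
The lower bounds are given by Lemma \ref{trees}. Since $1/|\Aut(C)|$ lies in $T_{2g}^{-1}\Z$, the number $S_g$ divides $T_{2g}$. It remains to show that the order of a $2$-group $G\subset\Aut(C)$ divides $4^gg!$.

By Theorem \ref{known}(i), $G$ acts faithfully on the Lie algebra of $\Pic^0(C)$, which has dimension $g$. Let $\chi$ be the character of this representation. The group $\Pic^0(C)$ is an extension of an abelian variety $J$ by a torus. The character of the torus part is integer-valued. The character of ${\rm Lie}(J)$ plus its conjugate is the character of $H_1(J,\Z)$. Hence $\chi+\overline\chi$ is integer-valued.

Every complex representation of a $2$-group is monomial. So in a suitable basis $G$ has a diagonal subgroup $A$ whose index divides $g!$. Let $\chi_1,\ldots,\chi_g$ be the diagonal characters of $A$. The set $\{\chi_i^{\pm1}\}$ is stable under the Galois group of $\Q$, because $\chi+\overline\chi$ is rational. Conjugate characters have the same kernel, so $A$ embeds in the product of the images of one character from each Galois orbit.

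An orbit of characters of order $2^e$ with $e\ge2$ has $2^{e-1}$ elements, and therefore contains at least $2^{e-2}$ of the $\chi_i$. It contributes a factor $2^e\le4^{2^{e-2}}$. An orbit of characters of order at most $2$ contains at least one $\chi_i$ and contributes at most $2$. Thus $|A|\le4^g$, and $|A|$ divides $4^g$.
\end{proof}

\begin{remark}
Restricting covers to the stack of smooth curves shows that the greatest common divisor of the degrees of its covers divides $T_{2g}$. Our lower bounds use the boundary, and we do not know the exact value in that case.
\end{remark}

\section{Explicit denominators for Gromov--Witten invariants}\label{section3}

Let $X$ be a projective variety with an ample and globally generated line bundle $L$. Fix a curve class $\beta$ and put $d=L\cdot\beta$. The stabilization morphism from $\Mb_{g,n}(X,\beta)$ to the stack of stable curves is usually not representable, because of multiple covers of rational curves. To measure this, let
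$$
\Pi_d\subset X\times X
$$
be the closure of the set of pairs of points lying on an irreducible rational curve of $L$-degree at most $d$. We put $\dim\emptyset=-1$.

\begin{theorem}\label{maps}
Let $m$ be an integer such that $m>\dim\Pi_d$ and $2g-2+n+md>0$. Then $\Ind(\Mb_{g,n}(X,\beta))$ divides $T_{2g}\,(d!)^m$.
\end{theorem}

\begin{proof}
Let $\cZ\to\Mb_{g,n}(X,\beta)$ be representable, with $\cZ$ integral and proper. We shall construct an alteration of $\cZ$, of degree dividing $(d!)^m$, which has a representable morphism to $\Mb_{g,n+md}$. The theorem then follows from Lemma \ref{basic}(ii) and Theorem \ref{curves}(i).

Let $f_\eta:C_\eta\to X$ be the stable map at the geometric generic point of $\cZ$. We choose divisors $D_1,\ldots,D_m\in|L|$, defined over $\C$, with two properties:
\begin{itemize}
\item[(a)] for every $(x,y)\in\Pi_d$ some $D_i$ contains neither $x$ nor $y$;
\item[(b)] the divisors $f_\eta^*D_i$ are pairwise disjoint, and each consists of $d$ distinct smooth unmarked points of $C_\eta$.
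\end{itemize}
A general choice satisfies (a). Indeed, $|L|$ has no base points, so for general $D$ the set $(D\times X)\cup(X\times D)$ contains no component of a given closed subset of $X\times X$. After $m>\dim\Pi_d$ intersections with such sets nothing is left of $\Pi_d$. Property (b) is a non-empty open condition over the field of definition of $f_\eta$, by Bertini's theorem. The $\C$-points of $|L|^m$ remain Zariski dense over that field, so both properties can be achieved.

Property (b) holds over a smooth dense open substack $\cU\subset\cZ$. The orderings of the points of each of the $m$ divisors form a torsor over $\cU$ under a product of $m$ symmetric groups on $d$ letters. Let $\cU'$ be a connected component of this torsor. Its degree over $\cU$ divides $(d!)^m$. Regarding the ordered points as new markings, we embed $\cU'$ in
$$
\cZ\times_{\Mb_{g,n}(X,\beta)}\Mb_{g,n+md}(X,\beta).
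$$
Let $\cZ'$ be its closure. Both projections of this fiber product are representable. So $\cZ'\to\cZ$ is an alteration of degree dividing $(d!)^m$, and $\cZ'\to\Mb_{g,n+md}(X,\beta)$ is representable.

Let $f:C\to X$ be the $(n+md)$-pointed stable map at a closed point of $\cZ'$. We claim that the pointed curve $C$ is itself stable. Call a point of the normalization of $C$ special if it lies over a node or a marking.

First we observe the following. If a component $R$ of $C$ is not mapped into $D_i$, then every point $z\in R\cap f^{-1}(D_i)$ is a node or a marking. To see this, take a family $\mathcal C$ over a discrete valuation ring, pulled back from $\cZ'$, with special fiber $C$ and with generic point in $\cU'$. Suppose that $z$ is not a node. The pull-back of $D_i$ is a Cartier divisor on the regular surface $\mathcal C$ near $z$. It passes through $z$ and does not contain $R$, so it has a horizontal component through $z$. On the generic fiber the preimage of $D_i$ consists of markings. Hence this component is a marked section, and $z$ is marked.

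Suppose now that the normalization of a component $R$ is rational and has at most two special points. Since $f$ is stable, $R$ is not contracted, and $f(R)$ is a rational curve of degree at most $d$. Choose two points of the normalization that include all the special ones, and let $x,y\in X$ be their images. Then $(x,y)\in\Pi_d$. For each $i$ there are two possibilities. If $f(R)\subset D_i$, then $D_i$ contains both $x$ and $y$. Otherwise $R$ meets $f^{-1}(D_i)$, because $L$ is ample, and by the observation above $D_i$ contains $x$ or $y$. This contradicts (a).

The only other way for $C$ to be unstable is to be a smooth curve of genus one without markings. This is excluded by $2g-2+n+md>0$, and the claim is proved.

Thus forgetting the map defines a morphism $\cZ'\to\Mb_{g,n+md}$ which contracts no components. The automorphism group of a point of $\cZ'$ injects into that of the pointed map $f$, which is a subgroup of that of the pointed curve $C$. So this morphism is representable, as required.
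\end{proof}

\begin{corollary}\label{GW}
Suppose that $X$ is smooth of dimension $r$. For every class $\alpha\in H^*(\Mb_{g,n}(X,\beta),\Z)$, the denominator of $\int_{[\Mb_{g,n}(X,\beta)]^{\rm vir}}\alpha$ divides
\begin{itemize}
\item[(i)] $T_{2g}\,(d!)^{2r+1}$ in all cases;
\item[(ii)] $T_{2g}\,(d!)^{3}$ if $X$ has finitely many rational curves of degree at most $d$;
\item[(iii)] $T_{2g}$ if $X$ has no such curves and $2g-2+n>0$.
\end{itemize}
\end{corollary}

\begin{proof}
The obstruction theory of stable maps has a global resolution \cite{Beh}. Apply Proposition \ref{virtual} and Theorem \ref{maps} with $m=2r+1$, $m=3$ and $m=0$, respectively. In the first two cases the inequality $2g-2+n+md>0$ holds whenever the stack is non-empty.
\end{proof}

The corollary applies in particular to all descendant invariants with insertions in $H^*(X,\Z)$, with or without Hodge classes. For a fixed prime the valuation of our bound is at most linear in $g$ and $d$, and it does not depend on $n$. This has an analytic consequence. Let $\gamma_1,\ldots,\gamma_s\in H^{\rm even}(X,\Z)$, put $\mathbf t=\sum_{a,i} t_{a,i}\,\tau_a(\gamma_i)$, and consider the descendant potential
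$$
F=\sum_{g,n,\beta}\frac{\hbar^{2g-2}\,q^{L\cdot\beta}}{n!}\,\langle\mathbf t,\ldots,\mathbf t\rangle^X_{g,n,\beta}.
$$

\begin{corollary}\label{padic}
Suppose that $X$ is smooth of dimension $r$. For every prime $p$, the series $F$ converges in $\C_p$ whenever
$$
0<|\hbar|_p<p^{-\frac{p}{(p-1)^2}},\qquad
|q|_p<p^{-\frac{2r+1}{p-1}},\qquad
\sup_{a,i}|t_{a,i}|_p<p^{-\frac1{p-1}}.
$$
\end{corollary}

\begin{proof}
For each triple $(g,n,d)$ only finitely many terms are non-zero. We have $v_p(k!)\le k/(p-1)$, and hence $v_p(T_{2g})\le 2gp/(p-1)^2$. By Corollary \ref{GW}(i), the terms tend to zero as $g+n+d\to\infty$.
\end{proof}

It remains to see how far Theorem \ref{maps} is from being optimal. We use Givental's formula for the $J$-function of projective space \cite{Giv}. If $H$ is the hyperplane class and $d\geq1$, it reads
\begin{equation}\label{J}
\sum_{a\ge0}z^{-a-2}\,{\rm ev}_*\bigl(\psi^a\cap[\Mb_{0,1}(\P^r,d)]\bigr)=\prod_{j=1}^d(H+jz)^{-r-1}.
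\end{equation}
Recall that $\Mb_{0,1}(\P^r,d)$ is smooth and irreducible of dimension $(r+1)d+r-2$.

\begin{lemma}\label{Jvaluation}
Let $r\ge1$, and let $p>2r$ be a prime with $d/2<p\le d$. Then
$$
v_p\left(\int_{\Mb_{0,1}(\P^r,d)}\psi^{(r+1)d+r-2}\right)=-(2r+1).
$$
\end{lemma}

\begin{proof}
By (\ref{J}), the integral is the coefficient of $H^r$ in $\prod_{j=1}^d(H+j)^{-r-1}$. The factors with $j\ne p$ are units in $\Z_{(p)}[[H]]$. The remaining factor is
$$
\sum_{i\ge0}(-1)^i\binom{r+i}{i}\frac{H^i}{p^{\,r+1+i}}.
$$
Since $p$ does not divide $\binom{2r}{r}$, the term $i=r$ contributes a number of valuation $-(2r+1)$. The terms with $i<r$ contribute numbers of greater valuation.
\end{proof}

\begin{theorem}\label{sharp}
Let $r,d\ge1$, and define the integer $\rho$ by
$$
T_{2g}\,(d!)^{2r+1}=\rho\cdot\Ind(\Mb_{g,n}(\P^r,d)).
$$
\begin{itemize}
\item[(i)] No prime $p>\max(d/2,2r)$ divides $\rho$.
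\item[(ii)] We have $\rho\le c_r^{\,d}$, where the constant $c_r$ depends only on $r$.
\end{itemize}
\end{theorem}

\begin{proof}
Put $\cX=\Mb_{g,n}(\P^r,d)$. We construct integral proper stacks mapping to $\cX$ by gluing stable maps and forgetting the surplus markings. Such morphisms are representable, so by Lemma \ref{basic}(i) the denominator of the integral of any integral class on these stacks divides $\Ind(\cX)$. By Theorem \ref{curves}(ii), for every $N\ge3$ there is an integral class on $\Mb_{g,N}$ with integral $1/T_{2g}$.

Attaching a contracted curve at the marked point gives a morphism
$$
\Mb_{g,n+3}\times\Mb_{0,1}(\P^r,d)\to\cX .
$$
Fixing a point in the second factor shows that $T_{2g}$ divides $\Ind(\cX)$, so $\rho$ divides $(d!)^{2r+1}$. This proves (i) for $p>d$. For the remaining primes in (i), use the product of the class above with the class from Lemma \ref{Jvaluation}.

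For (ii), let $p$ be a prime with $2r<p\le d$, and put $k=\lfloor d/(p+1)\rfloor$. Fix a point $o\in\P^r$. Let $B\subset\Mb_{0,2}(\P^r,1)$ be the variety of two-pointed lines whose first marking maps to $o$. Evaluation at the second marking is a birational morphism $B\to\P^r$. Let $\cA$ be the component of $B\times_{\P^r}\Mb_{0,1}(\P^r,p)$ that is birational to $\Mb_{0,1}(\P^r,p)$. After gluing, $\cA$ parametrizes one-pointed maps of degree $p+1$ sending the marking to $o$. By Lemma \ref{Jvaluation} it carries an integral class whose integral has valuation $-(2r+1)$.

Attach $k$ such maps to a curve of genus $g$ contracted to $o$. If $d>k(p+1)$, attach also a fixed stable map of genus zero and of the missing degree. We obtain a morphism $\Mb_{g,n+k+3}\times\cA^k\to\cX$, and the product class gives
$$
v_p(\Ind(\cX))\ge v_p(T_{2g})+(2r+1)k.
$$
Therefore
$$
\frac{v_p(\rho)}{2r+1}\le v_p(d!)-\left\lfloor\frac d{p+1}\right\rfloor\le\frac{2d}{p^2-1}+1 .
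$$
For $p\le2r$ we use $v_p(\rho)\le(2r+1)d/(p-1)$. Adding up, we get
$$
\frac{\log\rho}{2r+1}\le d\sum_{p\le2r}\frac{\log p}{p-1}+2d\sum_p\frac{\log p}{p^2-1}+\sum_{p\le d}\log p .
$$
The second sum converges, and the third is at most $d\log4$ by Chebyshev's estimate. This proves (ii).
\end{proof}

\begin{remark}
The integral in Lemma \ref{Jvaluation} is an ordinary descendant invariant of $\P^r$. Taking $d=p$, we see that the exponent $2r+1$ in Corollary \ref{GW}(i) cannot be lowered, even for descendant invariants of genus zero. The factor $T_{2g}$ cannot be replaced by a proper divisor, by Theorem \ref{curves}(ii).
\end{remark}

\end{document}
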